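\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{corollaryi}[theoremi]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\Zb}{\mathbb Z}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Nb}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{\curvearrowright}
\newcommand{\GonX}{G\curvearrowright X}
\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf 1}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Dynamical dimension and sharp shift embeddability]{Dynamical dimension, comparison, and sharp shift embeddability for all amenable groups}
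\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every action of a countable amenable group on a compact metrizable space with dynamical dimension less than $M/2$ embeds into the $M$-cubical shift, and that a generic continuous function gives an embedding. The action need not be free or minimal, and no markers, towers, or comparison are assumed. This extends the sharp embedding theorems of Naryshkin and Gutman--Liu, which require the Uniform Rokhlin Property (URP) and comparison, and that of Shi, which concerns the integers.

Our second result is that URP implies comparison for free actions of every countably infinite amenable group. Both proofs rest on a cancellation theorem in the type semigroup that holds in arbitrary covering dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\GonX$ be an action of a countable amenable group on a compact metrizable space. A continuous function $f:X\to[0,1]^M$ determines an equivariant map
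\[
I_f(x)=(f(gx))_{g\in G}
\]
into the $M$-cubical shift $([0,1]^M)^G$. The \emph{shift embeddability problem} asks when $f$ can be chosen so that $I_f$ is injective.

The first general answers were given in terms of mean dimension \cite{LW,Lin}. The condition $\mdim(\GonX)<M/2$ suffices for minimal $\Zb$-actions \cite{GT} and for $\Zb^d$-actions with the marker property \cite{GQT}, and the constant $M/2$ is optimal \cite{LT}. Naryshkin reached arbitrary amenable groups by assuming the Uniform Rokhlin Property (URP) together with dynamical comparison, a combination called URPC.

\begin{theorem}[{\cite[Theorem 6.17]{Nar}}]\label{thm: Nar}
A free action $\GonX$ of a countably infinite amenable group with URPC and $\mdim(\GonX)<M/2$ embeds into the $M$-cubical shift.
\end{theorem}

Gutman and Liu \cite{GuL} proved that under the same hypotheses a generic $f$ works. Some hypothesis beyond freeness is needed: Dranishnikov and Levin \cite{DL} constructed a free $\Zb$-action of mean dimension zero that embeds into no cubical shift. This led Meyerovitch \cite{Mey} to introduce the \emph{dynamical dimension}
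\[
\dim(X,G)=\sup_{\mathcal U}\ \inf_{\mathcal V\succeq\mathcal U}\ \sup_{\mu\in M_G(X)}\int\Big(-1+\sum_{V\in\mathcal V}\one_V\Big)\,d\mu .
\]
Here $\mathcal U$ ranges over finite open covers, $\mathcal V$ over their finite open refinements, and $M_G(X)$ is the set of invariant probability measures. He showed that this invariant is monotone under embeddings, equals $M$ for the $M$-cubical shift, vanishes exactly for actions with the small boundary property, and agrees with mean dimension under URP. He also showed that if $\dim(X,G)<M/2$, then a generic $I_f$ is an isomorphism with respect to every invariant measure, which gives an embedding when the action is distal. Shi \cite{Shi} obtained an embedding for every $\Zb$-action with $\dim(X,\Zb)<M/2$.

Our main result removes all restrictions on the amenable group and on the action.

\begin{theoremi}\label{thmi: embed}
Let $\GonX$ be an action of a countable amenable group on a compact metrizable space. If
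\[
\dim(X,G)<M/2,
\]
then the functions $f$ for which $I_f$ is an embedding form a dense $G_\delta$ subset of $C(X,[0,1]^M)$.
\end{theoremi}

The strict inequality is needed, because the two dimensions agree for the minimal examples of \cite{LT}. By the properties recalled above, the least $M$ for which $X$ embeds lies between $\dim(X,G)$ and $\lfloor2\dim(X,G)\rfloor+1$. In particular, every action with the small boundary property embeds into $[0,1]^G$. For mean dimension we obtain Theorem \ref{thm: Nar} and its generic version without the comparison hypothesis.

\begin{corollaryi}\label{cori: URP}
If a free action $\GonX$ of a countably infinite amenable group has URP and $\mdim(\GonX)<M/2$, then $I_f$ is an embedding for a generic $f\in C(X,[0,1]^M)$.
\end{corollaryi}

Our second result shows that this hypothesis was in fact automatic. Naryshkin introduced two covering conditions, property FCSB and property FCSB in measure. He proved that the latter is equivalent to URP, and that the former is equivalent to URPC for a large class of amenable groups. Glasner and Liu \cite{GlL} have since established comparison for all actions of amenable groups on zero-dimensional spaces. In arbitrary dimension we prove the following.

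\begin{theoremi}\label{thmi: URPC}
For a free action of a countably infinite amenable group on a compact metrizable space, URP implies comparison. Consequently URP, URPC, property FCSB, and property FCSB in measure are all equivalent.
\end{theoremi}

The proof of Theorem \ref{thmi: embed} reduces to finitely generated groups and then has three parts.
\begin{enumerate}
\item We perturb $f$ so that, of any two distant points with nearly the same image, one lies in a closed set $A$ of very small measure.
\item We write the approximate position of $A$ into the values of $f$. There may be no marker sets in $X$, but the distance function to a set with large gaps produces a local substitute.
\item We allot many private coordinates to each point of $A$ and record the point there. The allotment depends only on the data written in (ii), so two points with the same image use the same coordinates.
\end{enumerate}

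Part (i) is a quantitative form of Meyerovitch's almost embedding theorem. Like that theorem and Levin's work \cite{Lev}, it uses the Ostrand--Kolmogorov covers \cite{Ost}. The idea of encoding an auxiliary structure in a small portion of the signal comes from \cite{GT,GQT}, and we follow the spatial version in \cite{Nar}, from which we also take the device of staggered boundaries. Part (iii) and Theorem \ref{thmi: URPC} rest on a comparison theorem for subshifts of $[0,1]^G$ (Theorem \ref{thm: comparison}). Its model is the implication $3a\le2b\Rightarrow a\le b$ in the clopen type semigroup, which Glasner and Liu proved and iterated to absorb small remainders. We prove a version in arbitrary dimension with an error term, and the point is that the errors do not accumulate. Our local rules borrow from distributed algorithms for orienting edges \cite{GS}, and we break ties by ordering a free group, in the spirit of \cite{Min}.

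We do not settle Naryshkin's question whether the marker property implies URP for every amenable group. By Corollary \ref{cori: URP}, a positive answer would give the sharp embedding theorem in terms of mean dimension for all free minimal actions.

Section \ref{sec: prelim} fixes notation. Section \ref{sec: comparison} proves the comparison theorem and Theorem \ref{thmi: URPC}. Section \ref{sec: markers} constructs the local marker sets, and Section \ref{sec: almost} carries out part (i). Section \ref{sec: embed} proves Theorem \ref{thmi: embed}.

\section{Preliminaries}\label{sec: prelim}

Throughout, $G$ is a countable discrete group, possibly finite, acting on a nonempty compact metrizable space $X$ with a compatible metric $\rho$. The action need not be free. Except in Section \ref{sec: markers}, $G$ is amenable. We give $\Rb^M$ the maximum norm and write $t_+=\max(t,0)$. For $F\subset G$ finite, $A\subset X$, and $x\in X$, put
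\[
N_F(A,x)=|\{g\in F: gx\in A\}|.
\]

\begin{lemma}\label{lem: average}
Let $h$ be a bounded upper semicontinuous function with $\int h\,d\mu<t$ for all $\mu\in M_G(X)$. Then $|F|^{-1}\sum_{g\in F}h(gx)<t$ for all $x\in X$ and all sufficiently left-invariant $F$.
\end{lemma}

\begin{proof}
Otherwise a limit of empirical measures along a F{\o}lner sequence is an invariant measure with $\int h\,d\mu\ge t$.
\end{proof}

The \emph{factor generated by} a continuous function $f$ is the system $I_f(X)$, and $f$ is \emph{generating} if $I_f$ is injective. We regard subsets of a factor, and functions on it, as living on $X$ by pullback. We call $I_f$ an \emph{$\eps$-embedding} if $I_f(x)=I_f(y)$ implies $\rho(x,y)<\eps$. By compactness, this is an open condition on $f$.

We use subequivalence in the type semigroup as in \cite{Nar}. A sum $\sum_{i=1}^n[A_i]$ stands for the subset $\bigsqcup_iA_i\times\{i\}$ of $X\times\Nb$, and all subsets of $X\times\Nb$ below meet only finitely many sheets. A \emph{translation} is a map $(x,i)\mapsto(gx,j)$ from one sheet to another. For $A$ compact and $B$ open, $[A]\prec[B]$ means that $A$ is covered by finitely many open sets which translations carry onto pairwise disjoint subsets of $B$. For $A$ open, it means that this holds for every compact subset of $A$. The relation is transitive, is compatible with sums, and pulls back from factors. If $[A_1]\prec[B_1]$ and $[A_2]\prec[B_2]$, then $[A_1\cup A_2]\prec[B_1]+[B_2]$.

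The next lemma is a variant of \cite[Corollary 3.13]{Nar}.

\begin{lemma}\label{lem: counting}
If $A_i\subset X$ are closed, $B_j\subset X$ are open, and $\sum_i\one_{A_i}\le\sum_j\one_{B_j}$, then $\sum_i[A_i]\prec\sum_j[B_j]$.
\end{lemma}

\begin{proof}
For open $U$ and $V$, each of $[U]+[V]$ and $[U\cup V]+[U\cap V]$ is subequivalent to the other. In one direction, take an open $U'$ with $\overline{U'}\subset U$, place $U'$ and $V\setminus\overline{U'}$ in $U\cup V$, and place the part $U\cap V$ of $V$ in $U\cap V$. In the other, take an open $W$ with $\overline W\subset U\cap V$, place $W$ and $U\setminus\overline W$ in $U$, and place the part $V$ of $U\cup V$ in $V$.

Repeating this, any sum $\sum_i[U_i]$ of open sets can be sorted into the equivalent sum $\sum_{k\ge1}[\{\sum_i\one_{U_i}\ge k\}]$. By compactness, the assumed inequality persists for small open neighbourhoods of the $A_i$, and the claim follows.
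\end{proof}

For $\sigma=(\sigma_1,\dots,\sigma_N):X\to[0,1]^N$, put
\[
o_\sigma(x)=|\{\sigma_1(x),\dots,\sigma_N(x)\}\cap(0,1)|.
\]

\begin{lemma}\label{lem: cells}
Let $\sigma:X\to[0,1]^N$ be generating, let $I$ be a finite set, and let $\delta>0$. There are closed sets $Z_i$ and open sets $Z_i^+\supset Z_i$, for $i\in I$, such that
\begin{enumerate}
\item $X\setminus Z_i$ is a disjoint union of finitely many open sets, called \emph{cells}, of diameter less than $\delta$;
\item $\sum_i\mu(Z_i^+)\le\int o_\sigma\,d\mu$ for all $\mu\in M_G(X)$;
\item if $N=1$, then $\sum_i[Z_i^+]\prec[\{\sigma>0\}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finite $F\subset G$ and $\delta'>0$ so that $\rho(x,y)<\delta/2$ whenever $|\sigma(gx)-\sigma(gy)|<\delta'$ for all $g\in F$. For $(i,g)\in I\times F$ choose pairwise disjoint finite sets $T_{i,g}\subset(0,1)$, each cutting $[0,1]$ into intervals shorter than $\delta'$. Give them pairwise disjoint open neighbourhoods $T^+_{i,g}\subset(0,1)$. Let
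\[
Z_i=\bigcup_{g\in F}g^{-1}\{x:\sigma_l(x)\in T_{i,g}\text{ for some }l\},
\]
and define $Z_i^+$ in the same way from $T^+_{i,g}$. A cell is specified by the intervals containing the numbers $\sigma_l(gx)$. A point $x$ lies in at most $o_\sigma(x)$ of the sets $\bigcup_l\sigma_l^{-1}(T^+_{i,g})$, which gives (ii) and (iii).
\end{proof}

\section{Comparison in arbitrary dimension}\label{sec: comparison}

\subsection{Cancellation with an error term}

In this subsection $\alpha:X\to[0,1]$ is a generating function and $Q=\{\alpha>0\}$.

\begin{lemma}\label{lem: halving}
Let $A\subset X\times\Nb$ be compact and $B\subset X\times\Nb$ open.
\begin{enumerate}
\item If $3[A]\prec2[B]$, then $[A]\prec[B]+[Q]$.
\item If $2[A]\prec2[B]$ and $L\in\Nb$, then $A=A_1\cup A_2$ for compact sets with $[A_1]\prec[B]+[Q]$ and $L[A_2]\prec2[B]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k=3$ in case (i) and $k=2$ in case (ii), and let $I$ index the sheets met by $A$.

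\emph{The graph.} Apply Lemma \ref{lem: cells}, using the cells of $X\setminus Z_i$ on sheet $i$. Take $\delta$ so small that, in each of the $k$ copies of $A$, every cell meeting $A$ lies in one member of the cover witnessing $k[A]\prec2[B]$. Let $O$ be the union of these cells. We obtain an injection
\[
\pi:O\times\{1,\dots,k\}\to B\times\{1,2\}
\]
that is a translation on $C\times\{a\}$ for each cell $C$ and each $a$. Write $A=A'\cup A''$ with $A'\subset O$ and $A''\subset\bigsqcup_iZ_i^+\times\{i\}$ compact. Then $[A'']\prec[Q]$, and it remains to treat $A'$.

Call the points $v\in O$ \emph{vertices} and the pairs $(v,a)$ \emph{half-edges}. The \emph{label} of $(v,a)$ is $(C,a)$, where $C$ is the cell of $v$. Two half-edges are \emph{partners}, and form an edge, if $\pi$ sends them to the two copies of one point of $B$. Partners have different labels, as do different half-edges at one vertex. The two labels of an edge determine the translation between its endpoints, and having a partner with a prescribed label is an open condition.

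We shall let vertices \emph{claim} half-edges so that the set of claimed half-edges is open and contains no pair of partners. The composition of $\pi$ with the projection to $B$ is then injective on that set. Hence any compact set of vertices that all make a claim is subequivalent to $B$.

We first give a rule for vertices $v$ such that every half-edge within a certain distance $\varrho$ of $v$ has a partner. The rule depends only on the labels along walks of length at most $\varrho$ from $v$.

\emph{The rule for $k=3$.} Lift the graph over the orbit of a point $x$ to the vertex set $\{(g,i):(gx,i)\in O\}\subset G\times I$, with edges given by the same labels. The rule will be invariant under right translation, so it descends to $O$. Choose a finite $F\subset G$ with $|F\cap s^{-1}F|>\frac23|F|$ for each of the finitely many $s$ that carry a vertex to a neighbour. Put $R=|F||I|$ and $\varrho=3R$. Call a cycle \emph{short} if it has at most $R$ edges; loops and double edges count as cycles. Let $d(v)$ be the distance from $v$ to the union of the short cycles.

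Orient each edge from the first copy of $B$ to the second, and regard its pair of labels as a generator of a free group. Every cycle spells a nontrivial cyclically reduced word. Fix a total order on this free group that is invariant under left and right multiplication \cite[Chapter 3]{CR}.

If $d(v)=0$, let $w(v)$ be the largest word spelled by a short cycle starting at $v$, in either direction. The vertex $v$ claims the half-edge along which this cycle starts. Suppose that $v$ and $v'$ claim partners in this way, so that $w(v)=sa$ and $w(v')=s^{-1}b$ for a letter $s$. Rotating the cycles gives $as\le w(v')$ and $bs^{-1}\le w(v)$. Therefore
\[
w(v)=s(as)s^{-1}\le s\,w(v')s^{-1}=bs^{-1}\le w(v).
\]
The reduced words $sa$ and $bs^{-1}$ then coincide, which is impossible because $w(v)$ is cyclically reduced.

If $1\le d(v)\le R$, then $v$ claims the half-edges that lead to vertices with smaller $d$.

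If $d(v)>R$, consider the $|F|$ sets $Fh\times I$, $h\in G$, that contain $v$. In the subgraph induced on each of them, the component of $v$ is a finite tree. For a half-edge $\xi$ at $v$, let $m(\xi)$ be the average, over these $|F|$ trees, of the proportion of vertices lying beyond $\xi$. The three values of $m$ at $v$ sum to at most $1$, and $v$ claims the half-edges with $m\le1/3$. If $\xi,\xi'$ are partners and both endpoints have $d>R$, then each tree containing this edge contributes $1/|F|$ to $m(\xi)+m(\xi')$. Thus $m(\xi)+m(\xi')>2/3$, and they are not both claimed.

A vertex with $d\le R$ never claims a half-edge leading to larger $d$, and it claims one leading to equal $d$ only if $d=0$. So the three cases are compatible, and every vertex makes a claim.

\emph{The rule for $k=2$.} Following the two non-backtracking walks from a vertex displays it as the origin of a labelled line. The \emph{direction} of a vertex on this line is that of its first half-edge. Its \emph{colour} is the labelled segment of radius $2L+2$ around it, read in its direction. Order the finitely many colours, and call a vertex a \emph{peak} if its colour is maximal within distance $2L+2$. The gaps between consecutive peaks are bounded in terms of $L$ and the number of colours.

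Two peaks at distance at most $2L+2$ have the same colour, and we claim that they have the same direction. Otherwise the labels between them would be symmetric under reflection. The reflection would fix a vertex or an edge and exchange its two half-edges, whose labels differ.

Between consecutive peaks with the same direction, every vertex claims its half-edge in that direction. Between consecutive peaks with opposite directions, declare the middle vertex \emph{exceptional}. If there are two middle vertices, choose the one at which the oriented middle edge starts. Each other vertex claims in the direction of the peak on its side, and each peak claims in its own direction. No partners are both claimed, every nonexceptional vertex makes a claim, and exceptional vertices are more than $2L$ apart. Take $\varrho>L$ large enough to determine all this.

\emph{Interpolation.} Put $\Lambda=\varrho+2$. Choose a continuous $\gamma:O\to[0,1]$ with compact support and $\gamma=1$ on $A'$. Write $v^a$ for the vertex carrying the partner of $(v,a)$, and interpret $h(v^a)$ as $0$ if there is no partner. If $h$ is continuous with compact support in $O$, then $v\mapsto h(v^a)$ is continuous. Indeed, on each cell it is a finite sum of translates of restrictions of $h$ to cells. Starting from $D_0=\Lambda\gamma$, define
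\[
D_{j+1}(v)=\min\big\{D_j(v),\,1+\min_aD_j(v^a)\big\}.
\]
These functions stabilize after $\Lambda$ steps at a continuous function $D\le\Lambda$ with
\[
D(v)=\min\big\{\Lambda\gamma(v),\,1+\min_aD(v^a)\big\}.
\]

Let $v$ claim $(v,a)$ whenever $D(v^a)<D(v)-1/2$. In addition, if $D(v)>\Lambda-1/2$, let $v$ make the claims prescribed by the rule above. For such $v$ every half-edge within distance $\varrho$ has a partner, so the rule is defined and locally constant. The set of claimed half-edges is therefore open. A claim of the first kind leads to a vertex with $D<\Lambda-1/2$, which makes no claims of the second kind. So no partners are both claimed.

A vertex of $A'$ with $D<\Lambda$ makes a claim of the first kind, and one with $D=\Lambda$ is subject to the rule. This proves (i).

In case (ii), the vertices of $A'$ that make no claim lie in the open set $E$ of exceptional vertices with $D>\Lambda-1/2$. Send the $j$th copy of $v\in E$, for $1\le j\le L$, to the vertex $j$ steps away in the direction of $v$. This map is locally a translation, and it is injective because exceptional vertices on a line are more than $2L$ apart. Hence $L[E]\prec[O]\prec2[B]$. Finally, write $A'$ as the union of a compact set $A_2\subset E$ and a compact set of vertices that make a claim.
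\end{proof}

The error made in one application of the lemma is halved by the next. This gives the main result of the section.

\begin{theorem}\label{thm: comparison}
Let $\alpha:X\to[0,1]$ be generating and $Q=\{\alpha>0\}$. Let $A\subset X$ be closed and $n\in\Nb$. Suppose that for some nonempty finite $F\subset G$,
\[
nN_F(A,x)\le N_F(Q,x)\qquad\text{for all }x\in X.
\]
Then $n[A]\prec10[Q]$.
\end{theorem}

\begin{proof}
Let $K\subset X\times\Nb$ be compact. For $m\ge1$, Lemma \ref{lem: halving}(i) turns $3^m[K]\prec(2^m+2)[Q]$ into the same statement with $m-1$ in place of $m$. Hence
\[
3^m[K]\prec(2^m+2)[Q]\quad\Longrightarrow\quad[K]\prec3[Q].
\]
Given $c\in\Nb$, apply Lemma \ref{lem: halving}(ii) with $L=3^m$, where $2^m\ge2c$, and use this implication for the second piece. We obtain
\begin{equation}\label{eq: halving}
2[K]\prec2c[Q]\quad\Longrightarrow\quad[K]\prec(c+4)[Q].
\end{equation}

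By Lemma \ref{lem: counting}, $\sum_{g\in F}n[g^{-1}A]\prec\sum_{g\in F}[g^{-1}Q]$, so $|F|n[A]\prec|F|[Q]$. Choosing $m$ with $2^m\le|F|<2^{m+1}$, we get
\[
2^mn[A]\prec(2^{m+1}+8)[Q].
\]
By \eqref{eq: halving}, this statement for $m\ge1$ implies the same statement for $m-1$. The case $m=0$ is the conclusion.
\end{proof}

\subsection{From URP to URPC}

A \emph{marker set} is an open set that meets every orbit.

\begin{proposition}\label{prop: small}
For every marker set $V\subset X$ there is $\theta>0$ such that $[A]\prec10[V]$ for every closed $A$ with $\sup_{\mu\in M_G(X)}\mu(A)<\theta$.
\end{proposition}

\begin{proof}
Choose a compact $K\subset V$ and a finite $D\subset G$ with $DK=X$, and put $\theta=|D|^{-3}$. The closed set $A'=K\cap D^{-1}A$ satisfies $A\subset DA'$, and
\[
|D|\mu(A')<|D|^{-1}\le\mu(V)\qquad\text{for all }\mu\in M_G(X).
\]
By Lemma \ref{lem: average}, there is an $F$ with $|D|N_F(A',x)\le N_F(V,x)$ for all $x$. Choose a continuous $\alpha:X\to[0,1]$ with $\{\alpha=1\}=A'$ and $\{\alpha>0\}=V$. Theorem \ref{thm: comparison}, applied in the factor generated by $\alpha$, gives $|D|[A']\prec10[V]$. Since $A\subset DA'$, it follows that $[A]\prec10[V]$.
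\end{proof}

\begin{proof}[Proof of Theorem \ref{thmi: URPC}]
Recall that URP provides open castles with arbitrarily invariant shapes whose closed remainder has arbitrarily small measure, uniformly over $M_G(X)$. It implies the marker property \cite[Lemma 3.18]{Nar}. By \cite[Theorem 3.20]{Nar}, URPC follows once the remainder can also be made subequivalent to any prescribed marker set $U$.

By the marker property and \cite[Lemma 3.11]{Nar}, there is a marker set $V$ with $10[V]\prec[U]$. Proposition \ref{prop: small} then shows that every sufficiently small remainder is subequivalent to $U$. Thus URP implies URPC.

URPC implies property FCSB \cite[Proposition 4.5]{Nar}. That property implies property FCSB in measure, which is equivalent to URP \cite[Theorem 5.2]{Nar}.
\end{proof}

\section{Local marker sets}\label{sec: markers}

In this section $G$ is generated by a finite symmetric set $S$ containing the identity, and $|g|$ is the word length. We show that a closed set with large gaps is accompanied by thin marker sets. The constant $r$ below does not depend on how far apart the gaps are.

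\begin{lemma}\label{lem: markers}
For every $n\ge80$ there is $r=r(n)$ with the following property. Let $G\act X$ be any action, let $C\subset X$ be closed, and let $O\supset C$ be open. If $S^rC$ contains no orbit, then there are open sets $V_0,\dots,V_n\subset S^rO$ such that
\begin{enumerate}
\item $C\subset S^rV_0$, and $V_0\subset S^iV_i$ for all $i$;
\item if $S^kV_i\cap V_j\ne\emptyset$, then $|i-j|\le k+1$;
\item $10[V_0]\prec[V_1\cup\dots\cup V_{40}]$;
\item $N_E(V_i,x)\le4|S^nE|/n$ for all $i\le n/2$, finite $E\subset G$, and $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a word $w=(s_1,\dots,s_n)$ in the alphabet $S$, write $x^w_i=s_i\cdots s_1x$. Choose weights $\lambda_i:S\to[0,1/(10n)]$ such that the sums $\lambda(w)=\sum_i\lambda_i(s_i)$ are pairwise distinct. Choose $0<\eps<1/40$ so that any two of these sums differ by more than $4\eps$. Put
\[
P=2n+2,\qquad r'=P\lceil P/\eps\rceil,\qquad r=r'+P+n.
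\]

The open set $X\setminus S^rC$ meets every orbit, so it contains a compact set $K$ with $S^RK=X$ for some $R$. Shrink $O$ so that $S^r\overline O\cap K=\emptyset$. Take a continuous $\omega:X\to[0,R+1]$ equal to $0$ on $K$ and to $R+1$ on $S^rO$. Define
\[
\phi(x)=\min_{g\in G}\big(|g|+\omega(gx)\big),\qquad
\psi(x)=\min_w\big(\phi(x^w_n)+n+\lambda(w)\big).
\]
Then $\phi\le R$, both functions are continuous, and $|\phi(sx)-\phi(x)|\le1$ for $s\in S$. If $x\in S^{r'}O$, the first minimum is attained at an element of length greater than $P+n$. A geodesic word for this element gives a path of $P+n$ steps from $x$ along which $\phi$ drops by exactly $1$ at each step. At $x$ and at the next $P$ points of this path,
\begin{equation}\label{eq: psi}
\phi\le\psi\le\phi+1/10.
\end{equation}

Put $h=\dist(\psi,P\Zb)$ and
\[
V_0=\{x\in S^{r'}O: h(x)<h(gx)+\eps\text{ for all }g\in S^P\}.
\]
If a point violates the inequality, we can lower $h$ by $\eps$ by moving at most $P$ steps. This can happen at most $P/(2\eps)$ times in succession, so $C\subset S^{r'}V_0$. The descending path and \eqref{eq: psi} show that $h<6/10+\eps$ on $V_0$.

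For $x\in V_0$ let $m(x)$ be the multiple of $P$ nearest to $\psi(x)$. Cover $V_0$ by the two open \emph{classes}
\[
V^\pm=\{x\in V_0:\pm(\psi(x)-m(x))>-\eps\}.
\]
If $x,y\in V_0$ and $y\in S^{2n}x$, then $m(x)=m(y)$ and $|h(x)-h(y)|<\eps$. If they also lie in the same class, then $|\psi(x)-\psi(y)|<3\eps$.

Call $w$ \emph{admissible} for $x\in V_0$ if $\phi(x^w_n)+n+\lambda(w)<\psi(x)+\eps$. Let $V_i$ be the open set of all points $x_i^w$ with $x\in V_0$ and $w$ admissible for $x$. This gives (i). The Lipschitz bound for $\phi$ and \eqref{eq: psi} give, for admissible $w$,
\begin{equation}\label{eq: heights}
|\phi(x^w_i)+i-\psi(x)|\le1/10.
\end{equation}
Hence $\dist(\phi+i,P\Zb)<1$ on $V_i$, which proves (ii).

We claim that admissible paths from one class do not merge. Let $x,y$ lie in the same class, with admissible words $w,w'$, and suppose that $x^w_i=y^{w'}_j$. Then $|\psi(x)-\psi(y)|<3\eps$, so $i=j$ by \eqref{eq: heights}. Let $a$ and $a'$ be the total weights of the first $i$ letters of $w$ and $w'$. Following $w'$ for $i$ steps from $y$ and then the rest of $w$ gives
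\[
\psi(y)<\psi(x)+\eps+a'-a.
\]
By symmetry, $|a-a'|<4\eps$. Thus the first $i$ letters of the two words agree, and $x=y$.

The claim shows that $[V^\pm]\prec[V_i]$ for every $i$: cover $V^\pm$ by the open sets on which a given prefix of length $i$ extends to an admissible word. The sets $V_2,V_4,\dots,V_{40}$ are pairwise disjoint by (ii), so (iii) follows.

For (iv), fix a class and consider those $g\in E$ for which $gx$ is the $i$th point of an admissible path from that class. Choose one such path $(s_1,\dots,s_n)$ for each $g$. By the claim, the elements $s_j\cdots s_{i+1}g\in S^nE$, with $i\le j\le n$, are distinct for distinct pairs $(g,j)$. So each class contributes at most $|S^nE|/(n-i+1)\le2|S^nE|/n$ elements $g$.
\end{proof}

\section{Embedding outside a small set}\label{sec: almost}

In this section we assume that there are a generating function $\sigma:X\to[0,1]^N$ and a number $0<\beta<1/2$ such that
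\begin{equation}\label{eq: standing}
\int o_\sigma\,d\mu\le\beta M\qquad\text{for all }\mu\in M_G(X).
\end{equation}
Put $\theta_0=1/2-\beta$. The letter $c$ always denotes a coordinate in $\{1,\dots,M\}$.

\begin{lemma}\label{lem: flat}
Let $f\in C(X,\Rb^M)$ and $\delta,\tau>0$. There are $f'\in C(X,\Rb^M)$ with $\|f'-f\|<\delta$ and continuous functions $b_c:X\to[0,1]$ such that
\begin{enumerate}
\item $b=\frac1M\sum_cb_c$ satisfies $\int b\,d\mu\le\beta$ for all $\mu\in M_G(X)$;
\item on $\{b_c<1\}$, the function $f'_c$ takes finitely many values, each on a set of diameter less than $\delta$, and no two of these values differ by $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem: cells} with $I=\{1,\dots,M\}$, making the cells so small that they have diameter less than $\delta$ and $f$ varies by less than $\delta/2$ on each. Let $b_c$ equal $1$ near $Z_c$ and $0$ off $Z_c^+$. The closure of $\{b_c<1\}$ meets the cells of $X\setminus Z_c$ in disjoint compact sets. On these sets give $f'_c$ distinct constant values within $\delta$ of $f_c$, no two differing by $\tau$. Extend $f'_c-f_c$ by the Tietze theorem.
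\end{proof}

Later we shall alter a function arbitrarily on a thin set and shift it by a constant on another set. The following relation allows for both changes.

\begin{definition}
Fix a nonempty finite $E\subset G$ and $\tau>0$. A pair $(x,y)$ is \emph{$f$-linked} if, for every $g\in G$, all but at most $\theta_0|E|$ elements $a\in E$ satisfy
\[
f(agx)-f(agy)\in\{-\tau,0,\tau\}^M.
\]
\end{definition}

Translates of a linked pair are linked.

\begin{proposition}\label{prop: almost}
Fix $E$ and $\tau$. Let $f\in C(X,\Rb^M)$ and $\delta,\eps,\theta>0$. There are $f'\in C(X,\Rb^M)$ with $\|f'-f\|<\delta$, a closed set $A$, and an open set $A^+\supset A$ such that
\begin{enumerate}
\item $\mu(\overline{A^+})<\theta$ for all $\mu\in M_G(X)$;
\item if $(x,y)$ is $f'$-linked and $\rho(x,y)\ge\eps$, then $x\in A$ or $y\in A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $2\beta<1-\theta_0$, we can fix a small $t>0$ with
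\[
q_0=e^{-t(1-\theta_0)}\big(1+(e^{2t}-1)\beta\big)<1.
\]
Fix $\nu>0$ with $q=(1+\nu)(q_0+\nu)<1$. We construct nonempty open sets $\mathcal N_0\supset\mathcal N_1\supset\cdots$ in $C(X,\Rb^M)$ and positive continuous functions $w_j$ with two properties. First, $\int w_j\,d\mu\le q^j$ for all $\mu\in M_G(X)$. Second, $w_j(x)w_j(y)\ge1$ whenever $\rho(x,y)\ge\eps$ and the pair is linked for some function in $\mathcal N_j$. Start with the open $\delta$-ball $\mathcal N_0$ around $f$ and $w_0=1$.

Given $\mathcal N_j$ and $w_j$, Lemma \ref{lem: average} provides a finite set $F_0$ with
\[
|F_0|^{-1}\sum_{g\in F_0}w_j(gx)\le(1+\nu)q^j\qquad\text{for all }x.
\]
Choose a finite set $F$ with $2te^{2t}|Fg\triangle F|\le\nu|F|$ for all $g\in F_0$. Apply Lemma \ref{lem: flat} to obtain $f^*\in\mathcal N_j$ and functions $b_c$. Make the level sets in that lemma so small that their translates by $(EF)^{-1}$ have diameter less than $\eps$.

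There is an open neighbourhood $\mathcal N_{j+1}\subset\mathcal N_j$ of $f^*$ with the following property. If $f'\in\mathcal N_{j+1}$, the points $z,z'$ lie in $\{b_c<1\}$, and $f'_c(z)-f'_c(z')\in\{-\tau,0,\tau\}$, then $f^*_c(z)=f^*_c(z')$. Put
\[
h(x)=\frac1{|E||F|}\sum_{a\in E,\,g\in F}b(agx),\qquad v=e^{t(2h-1+\theta_0)},\qquad w_{j+1}=w_jv.
\]

Suppose that $\rho(x,y)\ge\eps$ and the pair is $f'$-linked for some $f'\in\mathcal N_{j+1}$. For each $g\in F$ and all but $\theta_0|E|$ elements $a\in E$, we have $b_c(agx)+b_c(agy)\ge1$ for every $c$. Hence $h(x)+h(y)\ge1-\theta_0$, and $v(x)v(y)\ge1$.

By convexity, $e^{2th}\le1+(e^{2t}-1)h$, so $\int v\,d\mu\le q_0$. The choice of $F$ gives $v(gx)\le v(x)+\nu$ for $g\in F_0$. By invariance of $\mu$,
\[
\int w_jv\,d\mu\le\int\frac1{|F_0|}\sum_{g\in F_0}w_j(gx)\,(v(x)+\nu)\,d\mu(x)\le q^{j+1}.
\]
This completes the induction.

Finally, choose $j$ with $2q^j<\theta$. Take any $f'\in\mathcal N_j$, and put $A=\{w_j\ge1\}$ and $A^+=\{w_j>1/2\}$.
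\end{proof}

\section{Dynamical dimension and shift embeddability}\label{sec: embed}

\subsection{Finitely generated groups}

\begin{proposition}\label{prop: fg}
Let $G$ be finitely generated and amenable, and suppose that \eqref{eq: standing} holds for a generating $\sigma$ and some $0<\beta<1/2$. For every $f\in C(X,\Rb^M)$ and $\delta,\eps>0$ there is $\tilde f\in C(X,\Rb^M)$ such that $\|\tilde f-f\|<\delta$ and $I_{\tilde f}$ is an $\eps$-embedding.
\end{proposition}

The function $\tilde f$ will carry three signals on top of a function given by Proposition \ref{prop: almost}. The first, $u$, warns that $A$ is nearby. Away from this warning, points with the same image are very close, so further signals can be read. The second signal determines a function $\kappa$ exactly. The third, $\xi$, records the points of $A$ at coordinates chosen in the factor generated by $\kappa$.

\begin{proof}
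Let $S$ be as in Section \ref{sec: markers}. All auxiliary functions below are continuous.

\medskip
\textbf{Step 1: the constants and the small set.}
Lemma \ref{lem: flat} gives $f^1$ with $\|f^1-f\|<\delta/2$, together with functions $b_c$. Choose $0<\tau<\delta/4$ so that distinct values of $f^1_c$ on $\{b_c<1\}$ differ by more than $2\tau$, and put $\eta=\tau/10$. Choose $0<\eps'\le\eps$ so that
\begin{equation}\label{eq: modulus}
\rho(x,y)<\eps'\ \Longrightarrow\ |f^1(x)-f^1(y)|<\eta/4\text{ and }\max_c|b_c(x)-b_c(y)|<1/4.
\end{equation}
Since $\beta<1/2$, Lemma \ref{lem: average} gives $r_0$ such that
\begin{equation}\label{eq: jointly flat}
\text{for all }x,y\text{ there are }g\in S^{r_0}\text{ and }c\text{ with }b_c(gx)+b_c(gy)<1.
\end{equation}
Choose $\zeta_1,\dots,\zeta_n:X\to[0,1]$ such that $\rho(x,y)\ge\eps$ implies $|\zeta_i(x)-\zeta_i(y)|=1$ for some $i$. With $r(\cdot)$ from Lemma \ref{lem: markers}, choose integers in the following order:
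\begin{gather*}
n_1\ge1280/\theta_0,\qquad r_1=r(n_1),\qquad L=r_1+3r_0+3,\\
n_2\ge\max\{4L,\,96|S^{r_0}|/\theta_0\},\qquad r_2=r(n_2),\qquad p=r_1+r_2+L.
\end{gather*}
Choose a nonempty finite $E\subset G$ with $|S^{n_1+n_2+r_0+r_2}E|\le2|E|$.

Apply Proposition \ref{prop: almost} to $f^1$ with this $E$ and $\tau$, at distance $\eps'$. We get $f^2$ with $\|f^2-f^1\|<\eta/8$ and sets $A\subset A^+$, which we take so small that $\Omega=S^{6p}A^+$ satisfies
\[
\mu(\overline\Omega)<\frac1{4n|S^p|}\qquad\text{for all }\mu\in M_G(X).
\]
By Lemma \ref{lem: average}, there is a nonempty finite $F$ such that, for all $x$,
\begin{equation}\label{eq: F}
N_F(\Omega,x)\le\frac{|F|}{4n|S^p|}\qquad\text{and}\qquad|\{g\in F:S^pg\subset F\}|\ge\tfrac34|F|.
\end{equation}
In particular, $\Omega$ contains no orbit. Fix $R$ with $F\subset S^R$.

\medskip
\textbf{Step 2: the warning signal.}
Apply Lemma \ref{lem: markers} with parameter $n_2$ to $S^{r_0}A\subset S^{r_0}A^+$, and denote the resulting set $V_0$ by $U_0$. Choose $\gamma:X\to[0,1]$ with support in $U_0$ such that $S^{r_0}A\subset S^{r_2}\{\gamma=1\}$. For $g\in S^{r_2}$ choose $\chi_g:[0,1]\to[0,1]$ with $\chi_g(0)=0$ and $\chi_g(1)=1$, so that the sets $\{0<\chi_g<1\}$ are pairwise disjoint. Put
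\[
u(x)=\max_{g\in S^{r_2}}\chi_g(\gamma(gx)),\qquad W=\supp u.
\]
Then $u=1$ on $S^{r_0}A$, and $W\subset S^{2p}A^+$.

If $0<u(ax)<1$, then $0<\chi_g(\gamma(gax))<1$ for some $g\in S^{r_2}$. In this case $gax\in U_0$, and the element $ga$ determines $g$, hence also $a$. Therefore
\begin{equation}\label{eq: u thin}
N_E(\{0<u<1\},x)\le N_{S^{r_2}E}(U_0,x)\le8|E|/n_2.
\end{equation}

\medskip
\textbf{Step 3: the exact signal.}
Put
\[
C=S^{4R+4p}A\setminus\Omega,\qquad O=X\setminus S^{4p}W.
\]
Then $C$ is closed and $C\subset O$. Every orbit that meets $C$ also meets $A$, which is disjoint from $S^{r_2}C$. So Lemma \ref{lem: markers} applies with parameter $n_2$ and gives sets $V_i$. The sets
\[
T^+=S^{r_0}V_0,\qquad T^-=S^{r_0}V_{2L}
\]
are disjoint. Their union $T$ satisfies $S^{2L+2r_0}T\subset S^{3p}O$, and so
\begin{equation}\label{eq: quiet}
S^{2L+2r_0}T\cap S^pW=\emptyset.
\end{equation}

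Choose compact sets $K^+\subset V_0$ and $K^-\subset V_{2L}$ with $C\subset S^{r_2}K^+$ and $K^+\subset S^{2L}K^-$. Choose $\gamma^\pm_c:X\to[0,1]$ equal to $1$ on $S^{r_0}K^\pm\cap\{b_c\le1/2\}$ and to $0$ off $T^\pm\cap\{b_c<3/4\}$. Choose $\iota:X\to[1/2,1]$ with $\{\iota=1\}=S^{R+p}A$. Define
\begin{gather*}
t^+_c=(2+\iota)\gamma^+_c,\qquad t^-_c=3\gamma^-_c,\qquad\kappa^\pm=\max_c\,(t^\pm_c-2)_+,\\
\kappa(x)=\min\Big\{\max_{g\in S^{L+r_0}}\kappa^+(gx),\ \max_{g\in S^{L+r_0}}\kappa^-(gx)\Big\}.
\end{gather*}

A point with $\kappa>0$ lies in both $S^{L+2r_0}V_0$ and $S^{L+2r_0}V_{2L}$. If it also lay in $S^{r_1}T$, then $S^{2L-3}V_0$ would meet $V_{2L}$, contrary to Lemma \ref{lem: markers}(ii). Together with \eqref{eq: quiet}, this gives
\begin{equation}\label{eq: safe}
S^{r_1}\{\kappa>0\}\cap(T\cup S^pW)=\emptyset.
\end{equation}

Let $x\in C$. Pick $z^+\in K^+\cap S^{r_2}x$ and $z^-\in K^-\cap S^{2L}z^+$, and then a point $z\in S^Lz^+\cap S^Lz^-$. By \eqref{eq: jointly flat}, applied to the pairs $(z^\pm,z^\pm)$, there is a point of $S^{r_0}z^+$ at which $\kappa^+=\iota$, and a point of $S^{r_0}z^-$ at which $\kappa^-=1$. Hence
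\begin{equation}\label{eq: kappa syndetic}
\max_{S^{r_2+L}x}\kappa\ \ge\ \kappa(z)\ \ge\ \min_{S^px}\iota\qquad(x\in C).
\end{equation}

\medskip
\textbf{Step 4: allotting coordinates.}
Let $Y$ be the factor generated by $\kappa$. Every orbit in $X$ that meets $\{\kappa>0\}$ also meets $T$. So by \eqref{eq: safe}, the set $S^{r_1}\{\kappa>0\}$ contains no orbit of $Y$. Apply Lemma \ref{lem: markers} in $Y$, with parameter $n_1$, to $\{\kappa\ge1/2\}\subset\{\kappa>0\}$. Taking the first of the resulting sets and the union of the next forty, we obtain open sets $U,V\subset S^{r_1}\{\kappa>0\}$ in $Y$ with
\begin{equation}\label{eq: UV}
\{\kappa\ge1/2\}\subset S^{r_1}U,\qquad10[U]\prec[V],\qquad N_E(V,x)\le320|E|/n_1.
\end{equation}
Choose $\chi:Y\to[0,1]$ with support in $U$ such that $\{\kappa\ge1/2\}\subset S^{r_1}\{\chi=1\}$, and put
\[
\alpha(x)=\chi(x)\max_{g\in S^{r_1}}\kappa(gx).
\]
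By \eqref{eq: kappa syndetic},
\begin{equation}\label{eq: alpha syndetic}
\max_{S^px}\alpha\ \ge\ \min_{S^px}\iota\ \ge\ 1/2\qquad(x\in C).
\end{equation}
Since $\kappa^+\le\iota$, we also have $\{\alpha=1\}\subset S^{2p}\{\iota=1\}=S^{R+3p}A$.

Consider the following closed subset of the factor generated by $\alpha$:
\[
A^\#=\{x:\alpha=0\text{ on }S^px,\text{ and }\alpha=1\text{ somewhere on }S^{R+p}x\}.
\]
We claim that $A\subset A^\#$. Let $x\in A\subset W$. Then $\alpha=0$ on $S^px$ by \eqref{eq: safe}. By \eqref{eq: F}, there is $g\in F$ with $gx\notin\Omega$. Thus $gx\in C$ and $\iota=1$ on $S^pgx$, so \eqref{eq: alpha syndetic} shows that $\alpha=1$ somewhere on $S^{R+p}x$.

Next we claim that
\begin{equation}\label{eq: domination}
nN_F(A^\#,x)\le N_F(\{\alpha>0\},x)\qquad\text{for all }x.
\end{equation}
We may assume that $Fx$ meets $A^\#$. Since $A^\#\subset S^{2R+4p}A$, we then have $Fx\subset S^{4R+4p}A$, so $Fx\setminus\Omega\subset C$. By \eqref{eq: alpha syndetic}, each point of $Fx\setminus\Omega$ lies in $S^p\{\alpha>0\}$, and hence not in $A^\#$. By \eqref{eq: F}, the left side of \eqref{eq: domination} is therefore at most $|F|/(4|S^p|)$. Also by \eqref{eq: F}, at least half of the elements $g\in F$ satisfy both $S^pg\subset F$ and $gx\notin\Omega$. So the right side is at least $|F|/(2|S^p|)$, which proves the claim.

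Theorem \ref{thm: comparison}, applied in the factor generated by $\alpha$, gives $n[A^\#]\prec10[\{\alpha>0\}]$. By \eqref{eq: UV}, it follows that $n[A^\#]\prec[V]$ in $Y$. Hence there are finitely many functions $\phi_j:Y\to[0,1]$, elements $g_j\in G$, and indices $i(j)\in\{1,\dots,n\}$ with the following properties. The sets $g_j\supp\phi_j$ are pairwise disjoint subsets of $V$, and for each $i$ the sets $\{\phi_j=1\}$ with $i(j)=i$ cover $A^\#$. Define a function $X\to[0,1]$, supported in $V$, by
\[
\xi(x)=\sum_j\phi_j(g_j^{-1}x)\,\zeta_{i(j)}(g_j^{-1}x).
\]

\medskip
\textbf{Step 5: the perturbation.}
Put
\[
\tilde f_c=f^2_c-\tau u+\frac\eta2\,\xi
+\big(f^1_c-f^2_c+\eta(t^+_c-1)\big)_+
-\big(f^2_c-f^1_c+\eta(t^-_c-1)\big)_+.
\]
The four terms added to $f^2_c$ vanish off $W$, $V$, $T^+$, and $T^-$, respectively. These sets are pairwise disjoint by \eqref{eq: quiet} and \eqref{eq: safe}. It follows that
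\begin{equation}\label{eq: size}
|\tilde f_c+\tau u-f^1_c|\le2\eta,
\end{equation}
and so $\|\tilde f-f\|<\delta$. Moreover, at every point,
\begin{equation}\label{eq: read plus}
t^+_c>2\iff\tilde f_c>f^1_c+\eta,\qquad\text{and then }\tilde f_c=f^1_c+\eta(t^+_c-1).
\end{equation}
Likewise, at every point where $u=0$,
\begin{equation}\label{eq: read minus}
t^-_c>2\iff\tilde f_c<f^1_c-\eta,\qquad\text{and then }\tilde f_c=f^1_c-\eta(t^-_c-1).
\end{equation}

\medskip
\textbf{Step 6: decoding.}
Let $I_{\tilde f}(x)=I_{\tilde f}(y)$. We prove four statements about every such pair. They then also hold for $(y,x)$ and for all translates $(gx,gy)$.

\smallskip
(a) \emph{The pair is $f^2$-linked.} Let $D=\{0<u<1\}\cup T\cup V$. By \eqref{eq: u thin}, \eqref{eq: UV}, and Lemma \ref{lem: markers}(iv), for every $z\in X$,
\[
N_E(D,z)\le\Big(\frac8{n_2}+\frac{16|S^{r_0}|}{n_2}+\frac{320}{n_1}\Big)|E|\le\frac{\theta_0}2|E|.
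\]
Off $D$ we have $\tilde f_c=f^2_c-\tau u$ with $u\in\{0,1\}$, which proves (a).

\smallskip
(b) \emph{If $x\notin S^{r_0}W$, then $\rho(x,y)<\eps'$.} Take $g$ and $c$ as in \eqref{eq: jointly flat}. By \eqref{eq: size}, the values $f^1_c(gx)$ and $f^1_c(gy)$ differ by at most $\tau+4\eta<2\tau$, so they are equal. Applying \eqref{eq: size} again gives $\tau|u(gx)-u(gy)|\le4\eta<\tau$. As $u(gx)=0$, we have $u(gy)<1$, and therefore $y\notin A$. Also $x\notin A$, because $A\subset W$. Now (b) follows from (a) and Proposition \ref{prop: almost}(ii).

\smallskip
(c) \emph{We have $\kappa(x)=\kappa(y)$.} Suppose that $t^+_c(x)>2$. Then $x\in T$ and $b_c(x)<3/4$. By \eqref{eq: quiet} and (b), $\rho(x,y)<\eps'$. So \eqref{eq: modulus} gives $b_c(y)<1$ and $f^1_c(x)=f^1_c(y)$. By \eqref{eq: read plus}, $t^+_c(y)=t^+_c(x)$. By symmetry and translation, $\kappa^+(gx)=\kappa^+(gy)$ for all $g\in G$.

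If $\kappa^+$ vanishes on $S^{L+r_0}x$, then $\kappa(x)=\kappa(y)=0$. Otherwise $S^{L+r_0}x$ and $S^{L+r_0}y$ both lie in $S^{2L+2r_0}T$, so they avoid $S^pW$ by \eqref{eq: quiet}. Thus $u=0$ on both. The same argument, now with \eqref{eq: read minus}, gives $\kappa^-(gx)=\kappa^-(gy)$ for $g\in S^{L+r_0}$. This proves (c).

\smallskip
(d) \emph{We have $\rho(x,y)<\eps$.} Suppose not. By (a) and Proposition \ref{prop: almost}(ii), we may assume that $x\in A\subset A^\#$. By (c), $x$ and $y$ have the same image in $Y$. Choose $i$ with $|\zeta_i(x)-\zeta_i(y)|=1$, and then $j$ with $i(j)=i$ and $\phi_j(x)=\phi_j(y)=1$. The points $g_jx$ and $g_jy$ lie in $V$, and
\[
|\xi(g_jx)-\xi(g_jy)|=1.
\]
On $V$ we have $\tilde f_c=f^2_c+\frac\eta2\xi$, so $|f^2_c(g_jx)-f^2_c(g_jy)|=\eta/2$.

On the other hand, \eqref{eq: safe} and (b) give $\rho(g_jx,g_jy)<\eps'$. By \eqref{eq: modulus} and $\|f^2-f^1\|<\eta/8$, the same difference is less than $\eta/2$. This contradiction proves (d), and with it the proposition.
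\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{thmi: embed}]
By the Baire category theorem, it suffices to show that for each $\eps>0$ the functions $f$ for which $I_f$ is an $\eps$-embedding are dense. Fix $f\in C(X,(0,1)^M)$ and $\delta>0$, so small that every function within $2\delta$ of $f$ takes values in $[0,1]^M$. Fix $0<\beta<1/2$ with $\dim(X,G)<\beta M$.

There is an open cover $\{V_1,\dots,V_N\}$ by nonempty sets of diameter less than $\eps$, on each of which $f$ varies by less than $\delta$, such that $\int(-1+\sum_l\one_{V_l})\,d\mu<\beta M$ for all $\mu\in M_G(X)$. Take a partition of unity with $\supp\phi_l\subset V_l$, and put
\[
\sigma_l=\phi_1+\dots+\phi_l,\qquad o=-1+\sum_l\one_{\supp\phi_l}.
\]
Then $o_\sigma\le o$, and $o$ is upper semicontinuous. As $H$ ranges over the finitely generated subgroups of $G$, the compact sets
\[
\Big\{\mu\in M_H(X):\int o\,d\mu\ge\beta M\Big\}
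\]
form a downward directed family with empty intersection. Hence one of them is empty. Fix the corresponding $H$.

Let $X'$ be the factor of $H\act X$ generated by $\sigma$. Since $H$ is amenable, every invariant measure on $X'$ lifts to an $H$-invariant measure on $X$. So $H\act X'$ satisfies \eqref{eq: standing}.

For points $x_l\in V_l$, the function $f'=\sum_l\phi_lf(x_l)$ factors through $X'$ and is within $\delta$ of $f$. Points at distance at least $\eps$ in $X$ have different values of $\sigma$. By compactness, their images in $X'$ are at distance at least some $\eps_1>0$. Proposition \ref{prop: fg} gives a function $\tilde f$ on $X'$, within $\delta$ of $f'$, whose $H$-translates separate points at distance at least $\eps_1$. Its pullback to $X$ is within $2\delta$ of $f$ and induces an $\eps$-embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cori: URP}]
Under URP we have $\dim(X,G)=\mdim(\GonX)$ by \cite[Section 9]{Mey}, so Theorem \ref{thmi: embed} applies. Alternatively, combine Theorem \ref{thmi: URPC} with \cite{GuL}.
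\end{proof}

\begin{thebibliography}{99}

\bibitem{CR}
A. Clay and D. Rolfsen.
{\it Ordered Groups and Topology.} Graduate Studies in Mathematics {\bf 176}, American Mathematical Society, 2016.

\bibitem{DL}
A. Dranishnikov and M. Levin.
A free $\Zb$-action by isometries on a compact metric space which is not embeddable into a cubical shift.
arXiv:2508.14628.

\bibitem{GS}
M. Ghaffari and H.-H. Su.
Distributed degree splitting, edge coloring, and orientations.
{\it Proc. 28th ACM--SIAM Symposium on Discrete Algorithms} (2017), 2505--2523.

\bibitem{GlL}
E. Glasner and C. Liu.
Comparison and almost finiteness for actions of amenable groups.
arXiv:2609.23702.

\bibitem{GuL}
Y. Gutman and C. Liu.
Generic sharp shift embedding for amenable group actions with the uniform Rokhlin property and comparison.
arXiv:2609.31735.

\bibitem{GQT}
Y. Gutman, Y. Qiao, and M. Tsukamoto.
Application of signal analysis to the embedding problem of $\Zb^k$-actions.
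{\it Geom. Funct. Anal.} {\bf 29} (2019), 1440--1502.

\bibitem{GT}
Y. Gutman and M. Tsukamoto.
Embedding minimal dynamical systems into Hilbert cubes.
{\it Invent. Math.} {\bf 221} (2020), 113--166.

\bibitem{Lev}
M. Levin.
Finite-to-one equivariant maps and mean dimension.
arXiv:2312.04689.

\bibitem{Lin}
E. Lindenstrauss.
Mean dimension, small entropy factors and an embedding theorem.
{\it Inst. Hautes \'Etudes Sci. Publ. Math.} {\bf 89} (1999), 227--262.

\bibitem{LT}
E. Lindenstrauss and M. Tsukamoto.
Mean dimension and an embedding problem: an example.
{\it Israel J. Math.} {\bf 199} (2014), 573--584.

\bibitem{LW}
E. Lindenstrauss and B. Weiss.
Mean topological dimension.
{\it Israel J. Math.} {\bf 115} (2000), 1--24.

\bibitem{Mey}
T. Meyerovitch.
A new notion of dimension for dynamical systems and shift embeddability.
arXiv:2601.13161.

\bibitem{Min}
I. Mineyev.
Groups, graphs, and the Hanna Neumann conjecture.
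{\it J. Topol. Anal.} {\bf 4} (2012), 1--12.

\bibitem{Nar}
P. Naryshkin.
URP, comparison, mean dimension, and sharp shift embeddability.
arXiv:2410.01757.

\bibitem{Ost}
P. A. Ostrand.
Dimension of metric spaces and Hilbert's problem 13.
{\it Bull. Amer. Math. Soc.} {\bf 71} (1965), 619--622.

\bibitem{Shi}
R. Shi.
A sharp embedding theorem for topological dynamical systems.
arXiv:2609.05664.

\end{thebibliography}
\end{document}
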